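# Sharp logarithmic thresholds for the energy identity of approximate harmonic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider maps of bounded energy from a closed surface to a closed manifold, with at most $m$ bubbles at each point and with tension fields bounded in $L\log^\alpha L$. Let $p_m=2,3,6,9,18,27,\dots$ for $m=1,2,3,\dots$. We prove that the energy identity holds for all targets if and only if $\alpha>p_m/2$. The no-neck property holds if and only if $\alpha>p_m$, and a uniform $W^{2,1}$ bound holds if and only if $\alpha\ge p_m$. We also determine which Morrey-type bounds on the tension imply the energy identity for any number of bubbles.

## 1. Introduction

Let $\Sigma$ be a closed Riemannian surface and $N\subset\mathbb R^L$ a closed smooth manifold. We consider maps $u_n\rightharpoonup u$ in $W^{1,2}(\Sigma,N)$, with energy $E(u_n)=\frac12\int|\nabla u_n|^2$ and tension fields
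$$\tau_n=\Delta u_n+\mathrm{II}(u_n)(\nabla u_n,\nabla u_n)\in L^1 .$$

A *bubble* is a nonconstant weak $W^{1,2}_{\rm loc}$ limit of $u_n(x_n+\lambda_n\,\cdot)$, in a conformal chart, with $\lambda_n\to0$. Two scales are *separated* if
$$\frac{\lambda_n}{\lambda_n'}+\frac{\lambda_n'}{\lambda_n}+\frac{d(x_n,x_n')}{\lambda_n+\lambda_n'}\to\infty .$$
A finite family of pairwise separated bubbles $(\omega_i,x_n^i,\lambda_n^i)$ is *complete* if no subsequence has a further bubble separated from all of them. For a complete family put
$$\mathcal R_n=u_n-u-\sum_i\Big(\omega_i\Big(\frac{\cdot-x_n^i}{\lambda_n^i}\Big)-\omega_i(\infty)\Big),$$
with each summand cut off in its chart. The *energy identity* states that $E(u_n)\to E(u)+\sum_iE(\omega_i)$. The *no-neck property* states that $\mathcal R_n\to0$ uniformly. We measure the tension by
$$\nu(r)=\sup_n\sup_{x\in\Sigma}\int_{B_r(x)}|\tau_n| .$$

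### Known results

For general targets, both properties hold when $\tau_n$ is bounded in $L^2$ (Ding–Tian [DT], Qing–Tian [QT]), in $L^{6/5}$ (Li–Zhu [LZ2]), or in any $L^p$ with $p>1$ (Wang–Wei–Zhang [WWZ]). See [LQ] for recent neck analysis with $L^p$ tension.

The weakest hypothesis on the tension alone that I know of is due to C. Wang [W]. He proved the energy identity when $\nu(r)\le Cr^a$ for some $a>0$. He obtained a $W^{2,1}$ bound if $\tau_n$ is also bounded in $L\log L$, and the no-neck property if it is also uniformly integrable in $L\log L$.

Under an $L\log L$ bound, Zhu [Z] constructed the bubble tree. The energy identity is known in that class for round spheres (Li–Zhu [LZ1]), or under an extra hypothesis on the Hopf differentials (Lamm–Sharp [LS]). In the other direction, the energy identity can fail under an $L^1$ bound (Parker [P]), and necks can form under an $L\log L$ bound [LZ1].

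### New results

For $m\ge1$ define $p_m$ by
$$p_{2k}=3^k,\qquad p_{2k+1}=2\cdot3^k .$$
We use the uniform Kato condition
$$\lim_{r\to0}\ \sup_{n,x}\int_{B_r(x)}|\tau_n(y)|\,|\log d(x,y)|\,dy=0. \tag{K}$$
Under (K), a subsequence has a complete family of bubbles (§3). The integral in (K) is at most $\nu(r)|\log r|+\int_0^r\nu(t)\,dt/t$. So (K) is automatic in the next theorem, except in part (a) with $m=1$. In that case (K) itself implies the hypothesis on $\nu$.

**Theorem 1.** *Assume (K), and suppose that a complete family has at most $m$ bubbles at each point of $\Sigma$.*

*(a) If $\nu(r)=o(|\log r|^{-p_m/2})$, then $\mathcal R_n\to0$ in $W^{1,2}$ and the energy identity holds.*

*(b) If $\nu(r)=o(|\log r|^{-p_m})$, then the no-neck property holds.*

*(c) If $\nu(r)=O(|\log r|^{-p_m})$ and $\tau_n$ is bounded in $L\log L$, then $u_n$ is bounded in $W^{2,1}$.*

**Theorem 2.** *There is a closed smooth Riemannian $4$-manifold $N$ such that, for every $\Sigma$ and every $m\ge1$, each of the following occurs for a sequence of smooth maps $\Sigma\to N$ with bounded energy, constant weak limit and exactly $m$ bubbles.*

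*(a) $\tau_n$ is bounded in $L\log^{p_m/2}L$, and the energy identity fails.*

*(b) $\tau_n$ is bounded in $L\log^{p_m}L$, and the no-neck property fails.*

*(c) $\tau_n$ is bounded in $L\log^\alpha L$ for each $\alpha<p_m$, and $\|u_n\|_{W^{2,1}}\to\infty$.*

Boundedness in $L\log^\alpha L$ means $\sup_n\int|\tau_n|\log^\alpha(2+|\tau_n|)<\infty$. Splitting at $|\tau_n|=1/r$ shows that it implies $\nu(r)=O(|\log r|^{-\alpha})$. The two theorems therefore give the three equivalences in the abstract.

In particular, the $L\log L$ energy identity for spheres does not extend to general targets, even with one bubble. Moreover, no single space $L\log^\alpha L$ works for all $m$. The exact condition that does work for all $m$ is the following.

**Corollary 3.** *Let $\nu_0$ be nondecreasing on $(0,1]$, with $\nu_0(r)\ge r$. The bound $\nu\le C\nu_0$ implies the energy identity along a subsequence, for all targets and all sequences of bounded energy, if and only if*
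$$\nu_0(r)=O(|\log r|^{-\alpha})\quad\text{as } r\to0,\ \text{ for every }\alpha .$$
*The same equivalence holds for the no-neck property.*

Thus the power decay in [W] can be replaced by this optimal condition, and the no-neck property needs no $L\log L$ hypothesis.

The proof of Theorem 1 uses Hélein's frames [H]. It also uses two ideas from [WWZ, Lemma 4.3]: the residue on a neck is almost real, and two bounds for the simple pole of the Hopf differential combine to give an exponent $1/3$. The new steps are error estimates linear in the local $L^1$ mass of the tension, and an exact count of the losses along the bubble tree. Theorem 2 shows that these losses occur. The balancing relation $|\rho|\simeq|F|^2$ in its proof corresponds to a necessary condition on necks found by Yin [Y].

## 2. Local estimates

In §§2–3 we assume (K) and work in a conformal coordinate disc $D_1\subset\mathbb C$ with the Euclidean metric. The measure $|\tau_n|\,dA$ is conformally invariant. We extend it by zero and usually omit the index $n$. Constants never depend on $n$.

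Write $A_t(x)=D_{2t}(x)\setminus D_t(x)$. The dot product is extended complex bilinearly, and $\Phi=u_z\cdot u_z$ is the Hopf differential. Set
$$V=|z|^{-1}*|\tau|,\qquad \varepsilon(t)=\sqrt t+\sup_{n,x}\int_{D_{\sqrt t}(x)}|\tau_n| .$$
The function $\varepsilon$ is increasing, and $\varepsilon(2t)\le C\varepsilon(t)$ by covering.

**Lemma 2.1.** *For $t\le1$,*
$$\frac1t\int_{D_t(x)}V+\int_{D_t(x)}V^2\le C\varepsilon(t).$$
*Moreover $\kappa(t):=\sup_{n,x}\int_{D_t(x)}V(z)|z-x|^{-1}\to0$ as $t\to0$.*

*Proof.* By covering we may take $t\le1/4$. The part of $\tau$ outside $D_{2t}(x)$ contributes at most $C\varepsilon(t)/t$ to $V$ on $D_t(x)$, as one sees by splitting it at distance $\sqrt t$. For the part inside $D_{2t}(x)$, use Fubini's theorem, (K), and
$$\int_{D_t(x)}\frac{dA(z)}{|z-\xi|}\le Ct,\qquad \int_{D_t(x)}\frac{dA(z)}{|z-\xi||z-\xi'|}\le C\log\Big(2+\frac t{|\xi-\xi'|}\Big).\qquad∎$$

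Call $\Omega\subset D_1$ *admissible* if it is a disc $D_s(x)$ with at most two discs $\overline D_{r_i}(x_i)$ removed, where the $D_{2r_i}(x_i)$ are disjoint and lie in $D_{s/2}(x)$. By reflection across the boundary circles, functions on $\Omega$ extend to $\mathbb C$ with Dirichlet integral increased by at most an absolute factor.

**Lemma 2.2** ([H], [WWZ, §3]). *Let $\eta>0$ be sufficiently small, depending on $N$. Suppose $\Omega$ is admissible and $\|\nabla u\|_{L^2(\Omega)}\le\eta$. Then there are a real matrix field $Q$ and a complex matrix field $B$ on $\Omega$ with*
$$|Q|\le C,\qquad \|B-I\|_\infty+\|\nabla B\|_2+\|\nabla Q\|_2\le C\eta,$$
*such that $G=B^TQu_z$ satisfies*
$$u_z=Q^TBG,\qquad G\cdot G=\Phi,\qquad G=H+K .$$
*Here $H$ is holomorphic on $\Omega$, and $K=\frac1{\pi z}*f$ with $|f|\le C|\tau|$. The constant $C$ depends only on $N$.*

*Proof.* We recall the argument, because we allow two holes. Let $P$ be the orthogonal projection onto $T_uN$. Minimize $\int_{\mathbb C}|\nabla Z|^2$ among $Z:\mathbb C\to\mathbb R^{2L\times L}$ with Hilbert–Schmidt norm at most $\sqrt L$ and
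$$Z^TZ=I,\qquad ZZ^T=\operatorname{diag}(P,I-P)\quad\text{on }\Omega .$$
A truncated extension of $\binom P{I-P}$ is a competitor, so $\|\nabla Z\|_2\le C\eta$.

The variations $Ze^{t\psi}$, with $\psi$ antisymmetric, show that $\theta=\frac12(dZ^TZ-Z^TdZ)$ is coclosed on $\mathbb C$. Also $d\theta=-dZ^T\wedge dZ$. The Lorentz space form of Wente's inequality [H, Chapter 3] gives $\|\theta\|_{L^{2,1}}\le C\|\nabla Z\|_2^2\le C\eta^2$.

Put $Q=Z^T\binom I0$ and $W=1_\Omega(\bar\partial Z^T)Z$. Then $W^T=-W$, and on $\Omega$
$$Q^TQ=P,\qquad \bar\partial(Qu_z)=WQu_z+\tfrac14Q\tau .$$
The product rule is valid because $\Delta u\in L^1$ and $Q\in W^{1,2}\cap L^\infty$.

Since $1/z\in L^{2,\infty}$, the equation $B=I+\frac1{\pi z}*(WB)$ is solved by contraction in $L^\infty$, and $\|\nabla B\|_2\le C\|W\|_2$. The matrix $B^TB$ is entire and tends to $I$ at infinity, so it equals $I$. Finally $\bar\partial G=\frac14B^TQ\tau$ on $\Omega$. Let $f$ be this function, extended by zero. ∎

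We say that $u$ is *small on* $\Omega$ if $\|\nabla u\|_{L^2(\Omega)}\le\eta$. In that case $|K|\le CV$ and $\|H\|_{L^2(\Omega)}\le C$. If $D_{2t}(x)\subset\Omega$, then $|H|\le C/t$ on $D_t(x)$, so Lemma 2.1 gives
$$\int_{D_t(x)}|\Phi-H\cdot H|\le C\int_{D_t(x)}\Big(\frac Vt+V^2\Big)\le C\varepsilon(t). \tag{2.1}$$

**Lemma 2.3.** *If $u_n$ is small on $D_{\lambda_n}(x_n)\subset D_1$, then a subsequence of $v_n=u_n(x_n+\lambda_n\,\cdot)$ converges uniformly and strongly in $W^{1,2}$ on $D_{1/4}$.*

*Proof.* We have $|\nabla u|\le C(|H|+V)$. Hence, for $x\in D_{1/2}$ and $t\le1/4$,
$$\int_{D_t(x)}\frac{|\nabla v_n|}{|z-x|}\le C(t+\kappa(t)).$$
By the potential form of Poincaré's inequality, the $v_n$ are equicontinuous on $D_{1/2}$. So a subsequence converges uniformly. Since $\Delta v_n$ is bounded in $L^1$, testing $\Delta(v_n-v_{n'})$ against a cutoff times $v_n-v_{n'}$ gives strong convergence. ∎

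Fix a smooth radial cutoff $\chi$, equal to $1$ on $D_1$ and supported in $D_2$. Define the moments
$$M_j(x,t)=-\frac1\pi\int\Phi\,(z-x)^j\,\bar\partial\Big[\chi\Big(\frac{z-x}t\Big)\Big],\qquad j=0,1 .$$

**Lemma 2.4.** *Let $u$ be small on an admissible domain containing $\{r<|z-x|<s\}$, where $s\ge100r$. Translate so that $x=0$, and write*
$$H=\sum a_jz^j,\qquad H\cdot H=\sum b_jz^j,\qquad a=a_{-1}.$$
*Put $e_-=\|H\|_{L^2(A_r)}$ and $e_+=\|H\|_{L^2(A_{s/2})}$, so that $e_\pm\le C$. Then*
$$\sum_{j\ge0}|a_jz^j|\le \frac{Ce_+}s\ \ (|z|\le s/4),\qquad \sum_{j\le-2}|a_jz^j|\le \frac{Ce_-r}{|z|^2}\ \ (|z|\ge4r). \tag{2.2}$$
*For $4r\le t\le s/8$,*
$$t|M_0(0,t)-b_{-1}|+|M_1(0,t)-b_{-2}|\le C\varepsilon(t), \tag{2.3}$$
$$s|b_{-1}|\le C(|a|+r/s), \tag{2.4}$$
$$|a|^2\le C\Big(|b_{-2}|+e_+^2\frac{t^2}{s^2}+\frac{r^2}{t^2}+\varepsilon(t)\Big). \tag{2.5}$$

*Proof.* Orthogonality gives $|a_j|\le Ce_+(2/s)^{j+1}$ and $|a_{-j-2}|\le Ce_-(2r)^{j+1}$ for $j\ge0$. These bounds imply (2.2), (2.4), and
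$$|b_{-2}-a\cdot a|\le Ce_+e_-\,r/s\le C(e_+^2t^2/s^2+r^2/t^2).$$
Replacing $\Phi$ by $H\cdot H$ in $M_j$ gives exactly $b_{-1-j}$. So (2.3) follows from (2.1).

For (2.5), start from $(2\pi\log2)\,a=\int_{A_t}H/\bar z$. Let $Q_t$ be the mean of $Q$ on $A_t$. The vector $\int_{A_t}Q_tu_z/\bar z$ is real, because its imaginary part is the integral of an angular derivative. Poincaré's inequality gives $\|B^TQ-Q_t\|_{L^2(A_t)}\le C_N\eta t$. Therefore
$$|\operatorname{Im}a|\le C_N\eta\|H\|_{L^2(A_t)}+C\|K\|_{L^2(A_t)}\le C_N'\eta\Big(|a|+e_+\frac ts+e_-\frac rt\Big)+C\varepsilon(t)^{1/2}.$$
Now use $|a|^2=\operatorname{Re}(a\cdot a)+2|\operatorname{Im}a|^2$. Fix $\eta$, depending only on $N$, small enough to absorb the term $\eta^2|a|^2$. ∎

## 3. Proof of Theorem 1

### The tree

Lemma 2.3 makes the usual extraction of bubbles available. Every sequence of rescalings with $\lambda_n\to0$ subconverges, strongly and locally uniformly, away from finitely many concentration points. Its tension tends to zero in $L^1_{\rm loc}$, so the limit extends to a smooth harmonic sphere [H, SU]. At a concentration point, rescaling by the concentration function produces a bubble of smaller scale.

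Nonconstant harmonic spheres have energy bounded below [SU], and separated bubbles use asymptotically disjoint energy. Hence a subsequence has a complete family. Completeness implies:

$(*)$ At any scale, energy concentrates only at the limiting positions of smaller members of the family. At a scale that tends to zero and is separated from all members, the limit is constant.

It suffices to prove the conclusions along a subsequence of any given subsequence. So we assume that all ratios of scales and distances converge in $[0,\infty]$. Centre $D_1$ at one blow-up point, with no other blow-up point in it.

For a nonempty set $I$ of bubbles at this point, let
$$\lambda_I=\max_{i,j\in I}\big(\lambda^i+|x^i-x^j|\big).$$
By separation, at most one $i\in I$ has $\lambda^i/\lambda_I\not\to0$. Partition the remaining indices by the relation $|x^i-x^j|=o(\lambda_I)$, and call the classes the *children* of $I$. If there is no such $i$, call $I$ a *ghost*; a ghost has at least two children. Each child $J$ satisfies $|J|<|I|$ and $\lambda_J=o(\lambda_I)$.

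Starting from the set of all bubbles at the point, we obtain a rooted tree. For a leaf $I=\{i\}$ put $x_I=x^i$. For any other vertex $I$, choose a child $J_0$ with the most elements, and among these one of smallest scale. Put $x_I=x_{J_0}$.

Let $\Lambda_I$ be the scale of the parent of $I$, with $\Lambda_I=1$ at the root. The neck of $I$ is
$$\mathcal N_I(R)=\{R\lambda_I<|z-x_I|<\Lambda_I/R\}.$$
Write $o_*(1)$ for a quantity whose $\lim_{R\to\infty}\limsup_{n\to\infty}$ is zero. By $(*)$,
$$\sup_{R\lambda_I\le t\le\Lambda_I/R}\Big(\|\nabla u\|_{L^2(A_t(x_I))}+\operatorname*{osc}_{A_t(x_I)}u\Big)=o_*(1). \tag{3.1}$$
Also by $(*)$, the maps rescaled at $(x_I,\lambda_I)$ converge strongly and uniformly on
$$\mathcal B_I(R)=D_{R\lambda_I}(x_I)\setminus\bigcup_{J\text{ child of }I}D_{\lambda_I/R}(x_J).$$
The limit is constant if $I$ is a ghost.

Below, $R$ is large and fixed, and then $n$ is large. Constants $C$ may depend on $R$, but constants $C_0$ do not.

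The set $\mathcal B_I(R)$ is covered by boundedly many discs of radius comparable to $\lambda_I$, on whose doubles $u$ is small. A partition of unity and (2.1) give
$$\Big|\int\Phi\,\bar\partial\phi\Big|\le C\varepsilon(\lambda_I)\|\nabla\phi\|_\infty\qquad\text{for }\phi\in C_c^\infty(\mathcal B_I(R)). \tag{3.2}$$
This holds for every fixed $R$.

### The induction

Each part of Theorem 1 implies the hypothesis of (a), which we now assume. Put
$$p=p_m,\qquad \varepsilon_I=\varepsilon(\sqrt{\lambda_I}),\qquad M_j(I)=M_j(x_I,4\lambda_I).$$
Then $\varepsilon_I^{2/p}|\log\lambda_I|\to0$.

Call $I$ *exceptional* if $m=2k$ and $I$ has two children with $k$ elements each. An exceptional vertex is a ghost and is the root. We prove the following statements by induction from the leaves.

- **(A)** $\lambda_I|M_0(I)|+|M_1(I)|\le C\varepsilon_I^{3^{1-|I|}}$.
- **(B)** $|M_1(I)|\le C\varepsilon_I^{2/p}$, unless $I$ is exceptional.
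- **(C)** $E(u,\mathcal N_I(R))=o_*(1)$.

**Step 1: crossing the neck of a child $J$.** By (C) for $J$, the map $u$ is small on $\mathcal N_J(R)$. Apply Lemma 2.4 with $r=R\lambda_J$ and $s=\lambda_I/R$. Put $q=r/s$ and $\delta=\varepsilon_I^{3^{1-|J|}}\ge\varepsilon_I$.

By (3.2), the bound (A) for $J$ also holds for the moments at radius $4r$. So (2.3) gives $r|b_{-1}|+|b_{-2}|\le C\delta$. Next, (2.5) with $t=\sqrt{rs}$ gives $|a|^2\le C(\delta+q)$. Together with (2.4),
$$s|b_{-1}|\le C\min\{\delta/q,\ \sqrt{\delta+q}\}\le C\delta^{1/3}.$$
Applying (2.3) at $t_I=\lambda_I/(8R)$ and at $4r$, we obtain
$$\lambda_I|M_0(x_J,t_I)|\le C\min\Big\{\delta^{1/3},\ \delta\frac{\lambda_I}{\lambda_J}\Big\},\qquad |M_1(x_J,t_I)-M_1(J)|\le C\varepsilon_I. \tag{3.3}$$

**Step 2: adding moments.** Apply (3.2), with a larger $R$, to
$$\phi=(z-x_I)^j\Big[\chi\Big(\frac{z-x_I}{4\lambda_I}\Big)-\sum_J\chi\Big(\frac{z-x_J}{t_I}\Big)\Big],\qquad j=0,1 .$$
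With (3.3) this gives
$$\begin{aligned}M_0(I)&=\sum_JM_0(x_J,t_I)+O(\varepsilon_I/\lambda_I),\\ M_1(I)&=\sum_J\big[M_1(J)+(x_J-x_I)M_0(x_J,t_I)\big]+O(\varepsilon_I).\end{aligned} \tag{3.4}$$
For a leaf the sums are empty, which proves (A) and (B).

For any other vertex, (A) follows from (3.3), (3.4) and $|J|\le|I|-1$. Since $x_I=x_{J_0}$, we also get
$$|M_1(I)|\le|M_1(J_0)|+C\varepsilon_I+C\sum_{J\ne J_0}\varepsilon_I^{3^{-|J|}} .$$
If $I$ is not exceptional, each $J\neq J_0$ satisfies $2|J|<m$, and hence $3^{|J|}\le p/2$. The child $J_0$ is never exceptional. This proves (B).

**Step 3: the residue on the neck of $I$.** Now let $r=R\lambda_I$. Let $s\le\Lambda_I/R$ be maximal such that
$$\|\nabla u\|_{L^2(\{r<|z-x_I|<s\})}\le\eta/2 .$$
For large fixed $R$ we have $s/r\to\infty$. Indeed, the rescaled maps converge strongly on compact subsets of $\{|z|\ge R\}$, and their limit has small energy there. Let $a$ be the residue from Lemma 2.4 on this annulus. We claim that
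$$|a|^2\le C\big(\varepsilon_I^{2/p}+r/s\big). \tag{3.5}$$
Use (3.2), (2.3) at $t=4r$, and (2.5) at $t=\sqrt{rs}\le\sqrt{\lambda_I}$. They show that it suffices to bound $|M_1(I)|$ by the right side of (3.5). If $I$ is not exceptional, this follows from (B).

Suppose $I$ is exceptional, with children $J_0,J_1$, so that $\lambda_{J_0}\le\lambda_{J_1}$. Put
$$x_i=x_{J_i},\qquad d=|x_1-x_0|,\qquad \ell=\lambda_{J_1}/d,\qquad \delta=\varepsilon_I^{3^{1-k}} .$$
Then $d/\lambda_I\to1$, $\ell\to0$ and $\delta^{2/3}=\varepsilon_I^{2/p}$. From (3.3) and (3.4),
$$|M_1(I)|\le C\delta/\ell. \tag{3.6}$$

For a second bound, consider the admissible domain
$$\Omega'=D_s(x_0)\setminus\big(\overline D_{R\ell d}(x_0)\cup\overline D_{R\ell d}(x_1)\big).$$
The map $u$ is small on $\Omega'$, by the choice of $s$, by (C) for the children, and because $I$ is a ghost. Let $H'$ be the holomorphic function given by Lemma 2.2 on $\Omega'$.

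Write $H'=H_0+H_1+H_\infty$. Here $H_i$ is the principal part on the annulus $\{R\ell d<|z-x_i|<d/2\}$, with residue $a^i$. The remainder $H_\infty$ is the regular part on $\{2d<|z-x_0|<s\}$. Put
$$g=|a^0|+|a^1|+\ell+d/s .$$
By (2.2), $|H'|\le Cg/d$ on $D_{10d}(x_0)\setminus\bigcup_iD_{d/4}(x_i)$.

On each of the two inner annuli we therefore have $e_+\le Cg$. We also have $|b_{-2}|\le C\delta$ there, by (2.3) at $t_I$, (3.3) and (A). So (2.5) with $t=\vartheta d$ gives
$$|a^i|^2\le C(\delta+\vartheta^2g^2+\ell^2/\vartheta^2),$$
with $C$ independent of $\vartheta\le1/16$. Choosing $\vartheta$ small and fixed, we get $g^2\le C(\delta+\ell^2+d^2/s^2)$. Hence
$$|M_1(I)|\le C\int_{A_{4\lambda_I}(x_0)}|\nabla u|^2\le C(g^2+\varepsilon_I)\le C(\delta+\ell^2+r/s).$$
Use this bound if $\ell\le\delta^{1/3}$, and (3.6) otherwise. This proves (3.5).

**Step 4: proof of (C).** Translate so that $x_I=0$. By (2.2),
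$$|\nabla u|\le C_0\Big(\frac{|a|}{|z|}+\frac{e_+}s+\frac{e_-r}{|z|^2}+V\Big)\qquad\text{for }4r\le|z|\le s/4. \tag{3.7}$$
By (3.1) and Lemma 2.1, both $e_\pm$ and $\int_{D_s}V^2$ are $o_*(1)$. The four end annuli are controlled by (3.1). Thus
$$\int_{r<|z|<s}|\nabla u|^2\le C_0|a|^2\log(s/r)+o_*(1).$$
The first term tends to zero by (3.5), since $\log(s/r)\le|\log\lambda_I|$ and $r/s\to0$. For large $R$ and $n$, maximality then forces $s=\Lambda_I/R$. This proves (C) and completes the induction.

### Conclusion

(a) The necks carry energy $o_*(1)$. On the remaining regions the maps converge strongly, after rescaling, to the weak limit, a bubble or a constant. Each of these profiles has energy $o_*(1)$ outside its own region. Hence $\mathcal R_n\to0$ in $W^{1,2}$, and the energy identity holds.

(b) By (3.5),
$$|a|\log(s/r)\le C\varepsilon_I^{1/p}|\log\lambda_I|+o(1), \tag{3.8}$$
and this now tends to zero. By (3.7),
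$$\int_{4r<|z|<s/4}\frac{|\nabla u|}{|z|}\le C_0\big(|a|\log(s/r)+e_++e_-+\kappa(s)\big)=o_*(1).$$
This integral bounds the total variation of the circular means of $u$. With (3.1), each neck has oscillation $o_*(1)$. So the weak limit is continuous at the blow-up point, and the profiles at the two ends of each neck take the same value there. Uniform convergence off the necks now gives $\mathcal R_n\to0$ uniformly.

(c) Differentiating $u_z=Q^TB(H+K)$ gives
$$|\nabla^2u|\le C\big((|\nabla Q|+|\nabla B|)|\nabla u|+|\nabla K|+|\nabla H|\big).$$
The first term is bounded in $L^1$. So is $\nabla K$, because Calderón–Zygmund operators map $L\log L$ to $L^1_{\rm loc}$. By (2.2) and Cauchy's estimates,
$$\int_{8r<|z|<s/8}|\nabla H|\le C\big(1+|a|\log(s/r)\big),$$
which is bounded by (3.8). The rest of $\Sigma$ is covered by boundedly many discs on whose doubles $u$ is small. On each of them $\int|\nabla H|\le C$. ∎

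## 4. The examples

Fix $m$, and put $k=\lfloor m/2\rfloor$ and $p=p_m$. We construct a chain of $m$ harmonic spheres with a logarithmic singularity of strength $\mu$ in the middle. It is balanced by singularities of strength only $O(\mu^p)$ at the ends. The notation $\simeq$ means comparability with constants independent of the small parameters.

### 4.1 The target

On $S=\mathbb C\cup\{\infty\}$ mark the points $q=0,1,\infty$, with coordinates
$$\zeta_0=10z,\qquad\zeta_1=10(z-1),\qquad\zeta_\infty=10/z .$$
The discs $U_q=\{|\zeta_q|<3\}$ have disjoint closures. Choose a conformal metric $g_0$ equal to $|d\zeta_q|^2$ on each $U_q$. Choose a smooth function $\beta\ge0$, $\beta\not\equiv0$, that vanishes on these discs. For a small $\delta_0>0$, give $N_0=S\times\{y\in\mathbb C:|y|<\delta_0\}$ the metric
$$(1+\beta|y|^2)g_0+|dy|^2 .$$
Over $U_q$, the coordinates $(\zeta_q,y)\in\mathbb C^2=\mathbb R^4$ are Euclidean. We always use these charts.

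The map $\iota(z)=(z,0)$ is isometric and totally geodesic, hence harmonic. Its second variation in a direction $(\xi,\upsilon)$ is
$$c\int|\bar\partial\xi|^2+\int\big(|d\upsilon|^2+2\beta|\upsilon|^2\big),\qquad c>0 .$$
So the kernel of its self-adjoint Jacobi operator $\mathcal J$ consists of the holomorphic vector fields on $S$. Such a field is determined by its values at the three marked points, and these values are arbitrary.

Let $\mathsf T=\mathbb C\times\{0\}$, and define the real orthogonal involution
$$\Theta(x,y)=\tfrac1{\sqrt2}(\bar x+\bar y,\ \bar x-\bar y).$$
It satisfies
$$\mathsf T\cap\Theta\mathsf T=\mathsf T^\perp\cap\Theta\mathsf T^\perp=\{0\}. \tag{4.1}$$
Identify a point $X$ in the chart at $\infty$ with $\Theta X$ in the chart at $0$, whenever the latter belongs to that chart. Only points with $|X|<4\delta_0$ are involved. This plumbing is a smooth Riemannian $4$-manifold, in which $\iota(S)$ has one transverse double point. Double a compact neighbourhood of $\iota(S)$ and extend its metric smoothly. The result is the closed manifold $N$.

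In $\mathbb R^4\otimes\mathbb C$ put
$$\mathbf n=(0,0,1,0),\qquad\mathbf e=\mathbf n+\Theta\mathbf n,\qquad\mathbf a=\tfrac12(1,-i,0,0).$$
Then $\mathbf a=\partial_{\zeta_q}\iota$ and $\Theta\mathbf e=\mathbf e$. Direct calculation gives
$$\mathbf a\cdot\Theta\mathbf a=\mathbf a\cdot\mathbf e=\mathbf n\cdot\Theta\mathbf a=\tfrac1{2\sqrt2},\qquad\mathbf n\cdot\mathbf e=1-\tfrac1{\sqrt2}. \tag{4.2}$$

### 4.2 Harmonic maps with prescribed singular parts

Take copies $S_1,\dots,S_m$ of $S$. For $1\le j<m$, *node $j$* is the pair consisting of $0\in S_j$ and $\infty\in S_{j+1}$. Denote their coordinates by $\zeta$ and $\tilde\zeta$. All other marked points are *free*.

If $m$ is odd, the free point $1\in S_{k+1}$ is the *source*. If $m$ is even, node $k$ is *central*. All other nodes are *ordinary*.

The small parameters are $\mu\in\mathbb R$ and, at each node, $\rho_j\in\mathbb C$ and $\ell_j\in\mathbb R^4$. At a central node we write $\rho_k=\sigma\tilde\sigma$ and use $\sigma,\tilde\sigma\in\mathbb C$ as parameters. Set $\mu_j=\mu$ at a central node and $\mu_j=0$ at ordinary nodes.

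The unknowns are maps $v_j\in C^{2,1/2}(S_j,N_0)$ near $\iota$, together with vectors that we call *forces*. We use them to define a singular part $s_q$ at each marked point.

* At a free point the force is $F_q\in\mathsf T$, except that $F_q\in\mu\mathbf n+\mathsf T$ at the source. Put $s_q=F_q\log|\zeta_q|$.
* At node $j$ the two forces are $F=F_j\in\mathbb R^4$ and $\tilde F=\mu_j\mathbf e-\Theta F$. Let $f,\tilde f$ be the harmonic extensions to the unit disc of $v_j|_{|\zeta|=1}$ and $v_{j+1}|_{|\tilde\zeta|=1}$. With $\rho=\rho_j$, the two singular parts are
$$\begin{aligned}s(\zeta)&=F\log|\zeta|+\Theta\big(\tilde f(\rho/\zeta)-\tilde f(0)\big)+\mu_j\mathbf e\log|1-\sigma/\zeta|,\\ \tilde s(\tilde\zeta)&=\tilde F\log|\tilde\zeta|+\Theta\big(f(\rho/\tilde\zeta)-f(0)\big)+\mu_j\mathbf e\log|1-\tilde\sigma/\tilde\zeta| .\end{aligned}$$

Put $u_j=v_j+\sum_q\chi(\zeta_q)s_q$. Define $\mathcal T_j=\tau(u_j)$ where all $|\zeta_q|>1/2$, and $\mathcal T_j=\Delta v_j$ on the discs $|\zeta_q|<1$. The definitions agree on the overlaps, because $s_q$ is harmonic there. By parallel transport, regard $\mathcal T_j$ as a $C^{0,1/2}$ section of $\iota^*TN_0$. Consider the system
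$$\mathcal T_j=0,\qquad\Theta v_{j+1}(\infty)-v_j(0)=\ell_j,\qquad v_j(q)\in\mathsf T^\perp\ \text{ for }q\text{ free}. \tag{4.3}$$
It is smooth in the unknowns and the parameters. When all parameters vanish, it is solved by $v_j=\iota$ with zero forces.

**The linearization in the unknowns is invertible.** There are as many scalar force unknowns as scalar point conditions, so the linearization is Fredholm of index zero. A solution $(\xi_j,\dot F_q)$ of the linearization of $\mathcal T_j=0$ satisfies
$$\mathcal J\Big(\xi_j+\sum_q\chi(\zeta_q)\dot F_q\log|\zeta_q|\Big)=2\pi\sum_q\dot F_q\,\delta_q .$$
Pairing with holomorphic vector fields shows that
$$\dot F_q\in\mathsf T^\perp\quad\text{at every marked point}. \tag{4.4}$$
For an element of the kernel, (4.4) and (4.1) imply that all forces vanish. Each $\xi_j$ is then a holomorphic vector field. The point conditions and (4.1) make it vanish at three points, so $\xi_j=0$.

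The implicit function theorem now gives a locally unique solution of (4.3), smooth in the parameters. If $\mu$ and all $\rho_j$ vanish, its forces vanish for every small $\ell=(\ell_j)$. Indeed, by (4.1) the system is then solved by Möbius reparametrizations of $\iota$.

Substitute $\rho_j=\mu^2r_j$ at ordinary nodes, and $\sigma=\mu\varsigma$, $\tilde\sigma=\mu\tilde\varsigma$ at the central node, with $r_j,\varsigma,\tilde\varsigma$ bounded. Then each $F_q/\mu$ is smooth in the new parameters. In particular, all forces are $O(\mu)$.

The argument for (4.4) also applies to the derivative in $\mu$ at $\mu=0$, $\ell=0$. With (4.1), it gives at that point
$$F/\mu=0\ \text{ at ordinary nodes},\qquad F/\mu=\tilde F/\mu=\mathbf n\ \text{ at the central node}. \tag{4.5}$$

### 4.3 Choosing the parameters

At a node we have $v_j=f$ and $v_{j+1}=\tilde f$ on the unit discs. Write $\partial f=\sum\alpha_i\zeta^i$ and $\partial\tilde f=\sum\tilde\alpha_i\tilde\zeta^i$. The coefficients are uniformly bounded, and $\alpha_0,\tilde\alpha_0$ are close to $\mathbf a$. On $1/2<|\zeta|<1$,
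$$\partial u_j=\sum_{i\ge0}\alpha_i\zeta^i+\frac F{2\zeta}+\sum_{i\ge0}c_i\zeta^{-i-2},\qquad c_i=-\rho^{i+1}\Theta\tilde\alpha_i+\tfrac12\mu_j\sigma^{i+1}\mathbf e .$$
So the Hopf differential $\sum b_i\zeta^i\,d\zeta^2$ has
$$\begin{aligned}b_{-1}&=F\cdot\alpha_0+2\sum\alpha_{i+1}\cdot c_i,\\ b_{-2}&=\tfrac14|F|^2+2\sum\alpha_i\cdot c_i,\\ b_{-3}&=F\cdot c_0+2\sum\alpha_i\cdot c_{i+1}.\end{aligned} \tag{4.6}$$
The symmetric formulas give the coefficients $\tilde b_i$ on the other side. At an ordinary node they imply
$$\tilde b_{-2}=b_{-2},\qquad\tilde b_{-3}=\rho\,b_{-1},\qquad b_{-3}=\rho\,\tilde b_{-1}. \tag{4.7}$$

We impose the conditions
$$b_{-2}=\tilde b_{-2}=0\quad\text{at every node}. \tag{4.8}$$
After division by $\mu^2$, these equations are smooth in the parameters. By (4.2) and (4.5), at $\mu=0$, $\ell=0$ they reduce to
$$r_j=0,\qquad 2\varsigma\tilde\varsigma-\varsigma=\tfrac1{\sqrt2},\qquad2\varsigma\tilde\varsigma-\tilde\varsigma=\tfrac1{\sqrt2}.$$
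The last two occur only for even $m$. They have a solution $\varsigma=\tilde\varsigma=\varsigma_0>1/2$, with complex Jacobian determinant $1-4\varsigma_0\ne0$. A second application of the implicit function theorem solves (4.8) for $r_j,\varsigma,\tilde\varsigma$ as smooth functions of small $(\mu,\ell)$.

At an ordinary node, (4.6), (4.8) and (4.2) give the first of the relations
$$|\rho|\simeq|F|^2,\qquad|b_{-1}|+|\tilde b_{-1}|\simeq|F|. \tag{4.9}$$
The second follows from the first and (4.6), because $|F\cdot\mathbf a|+|\Theta F\cdot\mathbf a|\simeq|F|$ by (4.1).

It remains to choose $\ell$. For $\rho\ne0$, substitution shows that $(f+s)(\zeta)=\Theta(\tilde f+\tilde s)(\rho/\zeta)$ holds exactly when
$$\ell_j=F_j\log|\rho_j|-\mu_j\mathbf e\log|\tilde\sigma|. \tag{4.10}$$
Interpret $F_j\log|\rho_j|$ as $0$ when $\rho_j=0$. Fix a small $\mu>0$. By (4.9), and since $|\sigma|\simeq|\tilde\sigma|\simeq\mu$, the right side of (4.10) is continuous in $\ell$ on a fixed small closed ball. It is $O(\mu|\log\mu|)$ there.

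Brouwer's fixed point theorem gives a solution $\ell=O(\mu|\log\mu|)$, which we fix. Then $v_j\to\iota$ in $C^2$ as $\mu\to0$.

### 4.4 The forces at the ends

**Lemma 4.1.** *For small $\mu>0$, every node satisfies $\mu^C\le|\rho_j|\le C\mu^2$. At every free point other than the source, $|F_q|\le C\mu^p$.*

*Proof.* On a given sphere $S_j$, let $b_i^q$ be the Laurent coefficients of the Hopf differential $\Phi\,dz^2$ in the coordinate $\zeta_q$. Between the circles $|\zeta_0|=3/4$ and $|\zeta_\infty|=3/4$, the function $\Phi$ is holomorphic except for a pole of order at most two at $z=1$. The residue theorem for $z\Phi$, $\Phi$ and $z^2\Phi$ gives
$$b^\infty_{-2}-b^0_{-2}=10b^1_{-1}+b^1_{-2}, \tag{4.11}$$
$$\tfrac1{10}b^\infty_{-3}-10b^0_{-1}=10b^1_{-1}, \tag{4.12}$$
$$10b^\infty_{-1}-\tfrac1{10}b^0_{-3}=10b^1_{-1}+2b^1_{-2}. \tag{4.13}$$
At a free point, $b^q_{-3}=0$ and $b^q_{-2}=|F_q|^2/4$. If the point is not the source, then also $|b^q_{-1}|\simeq|F_q|$, since $F_q\in\mathsf T$.

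If $m=1$, all $b^q_{-2}$ are $O(\mu^2)$. By (4.11)–(4.13) so are all $b^q_{-1}$, which proves the lemma.

Let $m\ge2$. On $S_j$ put $X_j=|b^0_{-1}|$ and $Y_j=|b^\infty_{-1}|$. Consider the last $k$ spheres, $j>m-k$.

If $j<m$, then (4.8) and (4.11) show that the small force at $1\in S_j$ satisfies $|F_q|\le C|F_q|^2$. So it is zero. On $S_m$, the force at $0$ has size comparable to $X_m$, and (4.11) shows that the force at $1$ is $O(X_m^2)$.

Now (4.12) gives $X_j\simeq|b^\infty_{-3}|$ on each of these spheres. Equations (4.13) and (4.7) give
$$Y_m\le CX_m^2,\qquad Y_j=|\rho_j|Y_{j+1}/100\quad(m-k<j<m).$$
At every ordinary node $j\ge m-k$, (4.7) gives $X_{j+1}\simeq|\rho_j|X_j$. Downward induction then yields $Y_{j+1}\le X_{j+1}\le X_j$. So (4.9) gives $|F_j|\simeq X_j$, and therefore
$$|\rho_j|\simeq X_j^2,\qquad X_{j+1}\simeq X_j^3. \tag{4.14}$$
The same argument applies to the first $k$ spheres, with the order reversed and with $X$ and $Y$ exchanged.

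Suppose $m=2k$. At the central node, (4.6), (4.5) and (4.2) show that $b_{-3}/\mu^3$ and $\tilde b_{-3}/\mu^3$ both tend to
$$\mathbf n\cdot\big(-\varsigma_0^2\,\Theta\mathbf a+\tfrac12\varsigma_0\mathbf e\big)+\varsigma_0^2\,\mathbf a\cdot\mathbf e=\tfrac12\varsigma_0\big(1-\tfrac1{\sqrt2}\big)\ne0 .$$
Hence $X_{k+1}\simeq Y_k\simeq\mu^3$. Applying (4.14) $k-1$ times gives $X_m\simeq Y_1\simeq\mu^{3^k}$.

Suppose $m=2k+1$. On $S_{k+1}$ we have $b^1_{-2}\simeq\mu^2$, and (4.11) gives $10b^1_{-1}=-b^1_{-2}$. By (4.7) and the inequalities above,
$$|b^\infty_{-3}|\le|\rho_k|Y_{k+1},\qquad|b^0_{-3}|\le|\rho_{k+1}|X_{k+1}.$$
So (4.12) and (4.13) give $X_{k+1}\simeq Y_{k+1}\simeq\mu^2$. Applying (4.14) $k$ times gives $X_m\simeq Y_1\simeq\mu^{2\cdot3^k}$.

In both cases, (4.14) also gives the bounds on $\rho_j$ at ordinary nodes. At a central node, $|\rho_k|\simeq\mu^2$. ∎

### 4.5 Gluing

At each node, remove the discs $|\zeta|\le|\rho_j|$ and $|\tilde\zeta|\le|\rho_j|$. Identify the annuli $|\rho_j|<|\zeta|,|\tilde\zeta|<1$ by $\zeta\tilde\zeta=\rho_j$. This produces a Riemann sphere, on which the maps $u_j$ fit together exactly by (4.10).

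The only singularities are logarithmic. They lie at the free points and, for even $m$, at $\zeta=\sigma$ in the central neck. We call this last point the source in the even case. Send the source to infinity by the global coordinate
$$w=1/\zeta_1\ \text{ on }S_{k+1}\quad(m\text{ odd}),\qquad w=(1-\sigma/\zeta)^{-1}\quad(m\text{ even}).$$
For $|w|\ge2$, the Euclidean formula for the map is
$$P_*-F_*\log|w|+h(1/w).$$
Here $P_*\to0$, $|F_*|\simeq\mu$, and $h$ is harmonic and uniformly bounded with $h(0)=0$.

We make three modifications.

1. At each free point other than the source, replace $\log|\zeta_q|$ by a fixed smooth function that agrees with it for $|\zeta_q|\ge1/2$.
2. Replace $h(1/w)$ by $\chi(\mu^pw)h(1/w)$.
3. For $|w|\ge2\mu^{-p}$, define the map to be $\gamma(\log|w|)$, where $\gamma$ is the geodesic of $N$ that continues the line $P_*-F_*t$.

On $|w|\le3\mu^{-p}$, all logarithmic terms are $O(\mu|\log\mu|)$. So the values there lie within $o(1)$ of $\iota(S)$, and we obtain a smooth map $U_\mu:\mathbb C\to N$.

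Only modifications 1 and 2 create tension. By Lemma 4.1,
$$\|\tau(U_\mu)\|_{L^1}\le C\mu^p,\qquad\|\tau(U_\mu)\|_{L^\infty}\le\mu^{-C}. \tag{4.15}$$
For the second bound, note that the Möbius changes of coordinate between $w$ and the $\zeta_q$ have normalized matrix entries at most $\mu^{-C}$.

On a neck, the non-logarithmic terms have gradient $O(1+|\rho|/|\zeta|^2)$. Their energy on $R|\rho|<|\zeta|<1/R$ is thus $O(R^{-2})$. The logarithmic terms have total energy $O(\mu^2|\log\mu|)$ on $|w|\le2\mu^{-p}$. Since $v_j\to\iota$, it follows that
$$E\big(U_\mu,\{|w|\le2\mu^{-p}\}\big)\to mE(\iota). \tag{4.16}$$

### 4.6 Proof of Theorem 2

Fix a conformal coordinate $z\in D_1$ on $\Sigma$. Fix a smooth function $\psi$ on $\Sigma\setminus\{0\}$ that equals $\log|z|$ on $0<|z|\le1/2$. For $\mu^{-1}\le T\le\mu^{-2}$ define the smooth map
$$u_{\mu,T}=\begin{cases}U_\mu(e^Tz),&|z|\le1/4,\\ \gamma(T+\psi),&\text{elsewhere.}\end{cases}$$
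By (4.15), its tension is a sum $\tau'+\tau''$ of terms with disjoint supports, where
$$\|\tau'\|_1\le C\mu^p,\qquad\|\tau'\|_\infty\le e^{3T},\qquad\|\tau''\|_\infty\le C\mu. \tag{4.17}$$
Using also (4.16), we obtain
$$\int|\tau|\log^\alpha(2+|\tau|)\le C_\alpha(\mu^pT^\alpha+\mu),\qquad E(u_{\mu,T})=mE(\iota)+\pi|F_*|^2T+o(1).$$

Let $\mu\to0$. The energies are bounded, and a subsequence converges weakly to a constant. Each $S_j$ gives a bubble that is a Möbius reparametrization of $\iota$. These bubbles are separated, because $\rho_j\to0$.

They also form a complete family. By (4.16) they exhaust the energy in $|z|\le2\mu^{-p}e^{-T}$. Outside that disc the gradient is at most $C\mu/|z|$ in the chart, and $O(\mu)$ elsewhere, which produces no bubble.

On the annulus $\mathcal A=\{e^{-2T/3}<|z|<e^{-T/3}\}$, the bubble terms in $\mathcal R_n$ tend to zero uniformly. The map itself traces a geodesic of length comparable to $\mu T\ge1$ there. Since $N$ has positive injectivity radius, the oscillation on $\mathcal A$ is bounded below. So the no-neck property fails for every allowed choice of $T$.

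(a) Take $T=\mu^{-2}$. The tension is bounded in $L\log^{p/2}L$, and the excess energy $\pi|F_*|^2T$ is bounded below.

(b) Take $T=\mu^{-1}$. The tension is bounded in $L\log^pL$.

(c) Take $T=\mu^{-1}|\log\mu|$. The tension is bounded in $L\log^\alpha L$ for each $\alpha<p$. On $\mathcal A$ the map is radial, so $|\nabla^2u|\ge|\partial_ru|/r=|F_*|/r^2$. Hence $\int_{\mathcal A}|\nabla^2u|\ge c\mu T\to\infty$. ∎

### 4.7 Proof of Corollary 3

Suppose $\nu_0(r)=O(|\log r|^{-\alpha})$ for every $\alpha$. Then (K) holds, a subsequence has a complete family, and Theorem 1(a) and (b) apply for every $m$.

Otherwise there are $\alpha>0$ and $r_n\to0$ with $\nu_0(r_n)\ge|\log r_n|^{-\alpha}$. Choose $m$ with $p_m\ge2\alpha$. Take $u_n=u_{\mu,T}$ with $T=\frac13|\log r_n|$ and $\mu=T^{-1/2}$. By §4.6, both the energy identity and the no-neck property fail along every subsequence.

It remains to check that $\nu\le C\nu_0$, which follows from (4.17). For $r\le r_n$,
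$$\int_{B_r(x)}|\tau_n|\le Cr^2/r_n\le Cr\le C\nu_0(r).$$
For $r\ge r_n$,
$$\int_{B_r(x)}|\tau_n|\le CT^{-p_m/2}+Cr^2\le C\nu_0(r_n)+Cr\le C\nu_0(r).\qquad∎$$
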